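\documentclass[a4paper,10pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{conj}[thm]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\oO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\dD}{\mathcal{D}}
\newcommand{\eE}{\mathcal{E}}
\newcommand{\nN}{\mathcal{N}}
\newcommand{\xX}{\mathcal{X}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\dR}{\mathbf{R}}
\newcommand{\Mb}{\overline{M}}
\newcommand{\GW}{\mathrm{GW}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\ob}{\mathrm{ob}}
\newcommand{\sfn}{\mathsf{n}}
\newcommand{\sfp}{\mathsf{p}}
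\newcommand{\sfd}{\mathsf{d}}

\title[GV/Pairs correspondence for holomorphic symplectic 4-folds]{The Gopakumar-Vafa/stable pairs correspondence for holomorphic symplectic 4-folds: primitive classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Using reduced Gromov-Witten theory, Cao, Oberdieck and Toda defined Gopakumar-Vafa (GV) type invariants of genus $0$, $1$ and $2$ on holomorphic symplectic 4-folds, and conjectured that they are reduced $\mathrm{DT}_4$ invariants of stable pairs. In this paper, we prove their conjecture for Pandharipande-Thomas pairs in every primitive curve class on every projective holomorphic symplectic 4-fold. In genus $1$ and $2$, the conjecture concerns only such classes. The proof perturbs a neighbourhood of the curves, preserving its volume form, until they move in families of the expected dimension.
\end{abstract}

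\maketitle

\noindent\textbf{MSC 2020}: 14N35, 14J42, 14J32

\section{Introduction}

\subsection{GV/Pairs conjecture on holomorphic symplectic 4-folds}
Curves of genus $g$ on a Calabi-Yau (CY) 4-fold move in families of expected dimension $1-g$, so only rational and elliptic curves are counted. Cao-Maulik-Toda \cite{CMT} conjectured that the resulting GV type invariants of Klemm-Pandharipande \cite{KP} are computed by stable pairs. Karpov-Thimm \cite{KaT} recently proved this, with a small correction for divisor insertions. On a holomorphic symplectic 4-fold all these invariants vanish. They are replaced by reduced invariants, which also see curves of genus two.

Let $X$ be a smooth complex projective 4-fold with a holomorphic symplectic form $\sigma$, and let $\beta\in H_2(X,\mathbb{Z})$ be a non-zero curve class. Let $P_n(X,\beta)$ be the moduli space of stable pairs $\oO_X\to F$ in the sense of \cite{PT}, with $[F]=\beta$ and $\chi(F)=n$. By Kiem-Li \cite{KL} and Kiem-Park \cite{KiP}, there are reduced virtual classes
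\[
[\Mb_{g,l}(X,\beta)]^{\red}\in A_{2-g+l}(\Mb_{g,l}(X,\beta))_{\mathbb{Q}},\qquad
[P_n(X,\beta)]^{\red}\in A_{n+1}(P_n(X,\beta))_{\mathbb{Q}}.
\]
The second depends on an orientation. For $\gamma_i\in H^*(X,\mathbb{Z})$, put
\begin{align*}
\GW_{g,\beta}(\gamma_1,\ldots,\gamma_l)&:=\int_{[\Mb_{g,l}(X,\beta)]^{\red}}\prod_{i=1}^l\ev_i^*\gamma_i,\\
P_{n,\beta}(\gamma_1,\ldots,\gamma_l)&:=\int_{[P_n(X,\beta)]^{\red}}\prod_{i=1}^l\pi_{P*}\big(\pi_X^*\gamma_i\cup\ch_3(\mathbb{F})\big),
\end{align*}
where $\mathbb{I}=(\oO\to\mathbb{F})$ is the universal pair and $\pi_X,\pi_P$ are the two projections.

We call $\beta$ \textit{primitive} if it is indivisible in $H_2(X,\mathbb{Z})/\mathrm{torsion}$. For such a class, the \textit{GV type invariants} of Cao-Oberdieck-Toda \cite{COT1} are
\begin{align*}
n_{0,\beta}(\gamma_1,\ldots,\gamma_l)&:=\GW_{0,\beta}(\gamma_1,\ldots,\gamma_l),\\
n_{1,\beta}(\gamma)&:=\GW_{1,\beta}(\gamma)+\tfrac{1}{24}\GW_{0,\beta}(\gamma,c_2(X)),\qquad \gamma\in H^4(X,\mathbb{Z}),\\
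n_{2,\beta}&:=\GW_{2,\beta}+\tfrac{1}{24}n_{1,\beta}(c_2(X))-\tfrac{1}{1152}\GW_{0,\beta}(c_2(X),c_2(X))-\tfrac{1}{24}N_\beta,
\end{align*}
where $N_\beta$ is the virtual number of nodal rational curves \cite{NO}:
\[
N_\beta:=\frac12\Big(\int_{[\Mb_{0,2}(X,\beta)]^{\red}}(\ev_1,\ev_2)^*[\Delta_X]-\int_{[\Mb_{0,1}(X,\beta)]^{\red}}\frac{\ev_1^*c(X)}{1-\psi_1}\Big).
\]
For imprimitive $\beta$, only $n_{0,\beta}$ is defined, by a multiple cover formula.

\begin{conj}\label{conj}\emph{(Cao-Oberdieck-Toda \cite{COT2})}
The spaces $P_n(X,\beta)$ can be oriented so that
\begin{enumerate}
\item $P_{n,\beta}(\gamma_1,\ldots,\gamma_l)=0$ for $n\geqslant2$;
\item $P_{1,\beta}(\gamma_1,\ldots,\gamma_l)=n_{0,\beta}(\gamma_1,\ldots,\gamma_l)$;
\item $P_{0,\beta}(\gamma)=n_{1,\beta}(\gamma)$, if $\beta$ is primitive;
\item $P_{-1,\beta}=n_{2,\beta}$, if $\beta$ is primitive.
\end{enumerate}
\end{conj}

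In \cite{COT2}, the conjecture is derived heuristically by assuming that all curves behave generically. It is verified there for primitive classes from one factor of a product of $K3$ surfaces, in low degrees on $T^*\mathbb{P}^2$, and, for a variant of stability, for exceptional curves on $\mathrm{Hilb}^2(K3)$.

\subsection{Main result}

\begin{thm}\label{main intro}\emph{(Theorem \ref{main})}
Conjecture \ref{conj} is true for every primitive curve class on every projective holomorphic symplectic 4-fold, and the invariants in it are integers.
\end{thm}

The orientation is the canonical one of Karpov \cite{K1}, multiplied by a sign which depends only on $n$.

\begin{rmk}
We do not treat parts (1) and (2) for imprimitive classes. In \cite{COT2}, the conjecture is also stated for $Z_t$-stable pairs, which are the pairs above when $t\gg0$. We work only in this chamber. As noted in \cite{COT2}, for primitive classes on irreducible hyperk\"ahler 4-folds the invariants do not depend on the generic parameter $t>n/\deg\beta$.
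\end{rmk}

\subsection{Proof of Conjecture \ref{conj}: regular families}
Reduced invariants of $X$ are ordinary invariants of a one-parameter deformation of $X$. So we study arbitrary families $Y\to B$ of possibly non-compact CY 4-folds. The formulas defining $n_{g,\beta}$ lift to homology classes $\sfn_g$ on the space of 1-cycles in the fibres, and stable pairs give classes $\sfp_n$ on the same space. We call an integral curve $C$ in a fibre \textit{regular} if the Kodaira-Spencer map surjects onto $H^1(C,T_{Y/B}|_C)$.

\begin{thm}\emph{(Theorem \ref{regular thm})}
On the locus of regular curves, $\sfp_n=0$ for $n\geqslant2$ and $\sfp_{1-g}=\sfn_g$ for $g=0,1,2$.
\end{thm}

This makes the heuristic computations of \cite{COT1,COT2} rigorous. The delicate point is genus two, where two components of the space of stable maps, both of excess dimension, meet over the nodal rational curves.

\subsection{Proof of Conjecture \ref{conj}: perturbation}
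It remains to make all curves regular (Proposition \ref{perturb}). We use two ideas of Pardon \cite{Par}: one reglues a neighbourhood of a curve along a divisor, and one adds a parameter to the base so that the regluing can depend on the curve. Volume preserving regluing appears in \cite{KaT}. Both papers work over simplicial complexes. We take the extra parameter in an affine variety and apply Siu's theorem on Stein neighbourhoods \cite{Siu}. This gives a single regluing over a smooth base. It also gives enough vector bundles to define the class of stable pairs by the formula of Oh-Thomas \cite{OT1}, which is easily compared with the reduced class.

The generators for CY 4-fold curve counting found in \cite{KaT} concern relative virtual dimensions $0$ and $1$, and may give another approach to parts (2) and (3). Part (4) concerns relative virtual dimension $-1$, which is outside that range. We do not use those generators. We do rely on the recent preprints \cite{K1,K2} for analytic moduli spaces of pairs, in the form stated in Theorem \ref{karpov}.

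\section{Definitions and virtual classes}

From now on, $H_*$ denotes Borel-Moore homology with rational coefficients.

\subsection{Review of curve counting in families}
A \textit{CY family} is a holomorphic submersion $Y\to B$ of complex manifolds, of relative dimension four, with a nowhere vanishing relative holomorphic volume form $\omega$. It need not be proper. We write
\[
b:=\dim B,\qquad T:=T_{Y/B},\qquad c_i:=c_i(T),
\]
so that $c_1=0$. Let $Z(Y/B)$ be the Barlet space of compact 1-cycles in the fibres. The spaces $\Mb_{g,l}=\Mb_{g,l}(Y/B)$ of non-constant stable maps and $P_n=P_n(Y/B)$ of compactly supported stable pairs have proper support maps $\rho$ to $Z(Y/B)$. Integration over the universal cycle gives
\[
\tau\colon H^m(Y,\mathbb{Z})\to H^{m-2}(Z(Y/B),\mathbb{Z}),
\]
and in both theories inserting $\gamma$ means capping with $\rho^*\tau(\gamma)$. The Behrend-Fantechi construction \cite{BF} gives classes
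\[
[\Mb_{g,l}]^{\vir}\in H_{2(b+1-g+l)}(\Mb_{g,l}),
\]
compatible with base change. We refer to \cite{Par,KaT} for these facts. The letter $\pi$ denotes the projection of a universal family to its base.

\begin{thm}\label{karpov}\emph{(Karpov \cite{K1,K2})}
For a CY family $Y\to B$, the following hold.
\begin{enumerate}
\item $P_n$ is a Hausdorff complex analytic space with a universal pair $\mathbb{I}$. It has a derived enhancement over $B$ with relative tangent complex
\[
\bT=\dR\pi_*\dR\mathcal{H}om(\mathbb{I},\mathbb{I})_0[1],
\]
and a relative $(-2)$-shifted symplectic form inducing Serre duality $\bT\cong\bT^\vee[-2]$.
\item There are local Darboux charts. In particular, $P_n$ with its obstruction theory is locally the zero locus of an isotropic section of an orthogonal bundle on a manifold submersive over $B$.
\item $\bT$ has a canonical orientation. It is compatible with isomorphisms of CY families, base change and restriction to open subsets of $Y$.
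\end{enumerate}
\end{thm}

\subsection{Virtual classes of stable pairs}
The virtual class in \cite{K2} is built by derived differential geometry. We use a cone formula instead, which requires a global resolution of $\bT$.

Fix $n$. Call an open subset of $Z(Y/B)$ \textit{admissible} if it is relatively compact in a Stein open subset over which $P_n$ has a $\rho$-ample line bundle $L$. By the Grauert-Remmert theorems, a coherent sheaf twisted by a high power of $L$ is then acyclic and globally generated over any given relatively compact Stein open subset. (If $P_n$ is not reduced, filter by powers of the nilradical.)

Thus perfect complexes have arbitrarily negative locally free resolutions over an admissible set. This is what the linear algebra of \cite[\S4]{OT1} requires. It gives a self-dual resolution
\[
\bT\cong[V\to\mathsf{E}\to V^*]
\]
in degrees $0,1,2$, where $\mathsf{E}$ is an oriented orthogonal bundle of rank $2r$ and $\operatorname{rk}V=r+n$. It also shows that any two such resolutions are related by deformations and by isotropic reductions along acyclic subcomplexes.

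The intrinsic normal cone of $P_n\to B$ embeds in $[\mathsf{E}/V]$. Its preimage $\mathsf{C}\subset\mathsf{E}$ has pure dimension $b+r+n$. It is isotropic, since this can be checked in the Darboux charts (see \cite[\S4]{OT1}, \cite[\S1]{Park}). Choose a positive definite real form $\mathsf{E}_{\mathbb{R}}\subset\mathsf{E}$. A non-zero isotropic vector has non-zero real part. So the real part $v^+$ of the tautological section over $\mathsf{C}$ vanishes exactly on $P_n$. Over the admissible set, we define
\begin{equation}\label{cone formula}
[P_n]^{\vir}:=e(\mathsf{E}_{\mathbb{R}},v^+)\cap[\mathsf{C}]\in H_{2(b+n)}(P_n),
\end{equation}
where $e(\mathsf{E}_{\mathbb{R}},v^+)\in H^{2r}(\mathsf{C},\mathsf{C}\setminus P_n)$ is the localized Euler class. The formula also applies when $P_n$ is a projective scheme. In that case, the localized Euler class agrees in homology with the square root Euler class of Oh-Thomas, by \cite{OT2}.

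\begin{lem}\label{base change}
The class (\ref{cone formula}) does not depend on the resolution. It is compatible with restriction to open subsets, with products of $B$ by a manifold, and with Gysin restriction to submanifolds $i\colon B'\hookrightarrow B$.
\end{lem}
\begin{proof}
A deformation of the resolution preserves the class by homotopy invariance. For a reduction $\mathsf{E}'=K^\perp/K$, the cone $\mathsf{C}$ is the preimage of $\mathsf{C}'$ in $K^\perp$, and $\mathsf{E}_{\mathbb{R}}\cong\mathsf{E}'_{\mathbb{R}}\oplus K$. So the two classes agree by the Thom isomorphism for $K$. Open subsets and products are now clear.

For $B'\subset B$, Vistoli's rational equivalence gives $i^![\mathsf{C}]=[\mathsf{C}_{B'}]$ in $H_*(\mathsf{C}\times_BB')$, where $\mathsf{C}_{B'}$ is the cone of the restricted family \cite{BF}. This equivalence is constructed canonically by blow-ups \cite{Kr}, so it exists for analytic spaces. Finally, $i^!$ commutes with capping with $e(\mathsf{E}_{\mathbb{R}},v^+)$.
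\end{proof}

\begin{defi}\label{classes}
Write $\mathsf{m}_g:=\rho_*[\Mb_{g,0}]^{\vir}$, and let $\Delta_{Y/B}\subset Y\times_BY$ be the diagonal. On $Z(Y/B)$, we define
\begin{align*}
\sfd&:=\frac12\rho_*\Big((\ev_1,\ev_2)^*[\Delta_{Y/B}]\cap[\Mb_{0,2}]^{\vir}\Big)-\frac12\rho_*\Big(\Big\{\frac{\ev_1^*c(T)}{1-\psi_1}\Big\}_3\cap[\Mb_{0,1}]^{\vir}\Big),\\
\sfn_0&:=\mathsf{m}_0,\qquad\qquad \sfn_1:=\mathsf{m}_1+\frac{\tau(c_2)}{24}\,\sfn_0,\\
\sfn_2&:=\mathsf{m}_2+\frac{\tau(c_2)}{24}\,\sfn_1-\Big(\frac{\tau(c_2)^2}{1152}+\frac{\tau(c_3)}{2880}\Big)\sfn_0-\frac{\sfd}{24}.
\end{align*}
On an admissible set, we define $\sfp_n:=\rho_*[P_n]^{\vir}$.
\end{defi}
Both $\sfn_g$ and $\sfp_{1-g}$ have degree $2(b+1-g)$, and both commute with base change.

\subsection{Reduced classes}\label{reduced}
Let $(X,\sigma)$ be as in the introduction, with $\beta$ effective. Contraction with $\sigma$ identifies $H^1(X,T_X)$ with $H^{1,1}(X)$. So we may fix $\kappa\in H^1(X,T_X)$ with $\int_\beta\kappa\lrcorner\,\sigma\neq0$.

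\smallskip\noindent\textbf{Stable maps}.
The form $\sigma$ gives a cosection of the obstruction sheaf. Its value on the obstruction $\ob_\kappa$ to deforming a map in the direction $\kappa$ is $\pm\int_\beta\kappa\lrcorner\,\sigma$. The cone lies set-theoretically in the kernel of the cosection \cite{KL}. The reduced class is its intersection with the zero section of that kernel.

\smallskip\noindent\textbf{Stable pairs}.
Here $\ob_\kappa=\kappa\lrcorner\,\mathrm{At}(I)\in\mathrm{Ext}^2(I,I)_0$. It is isotropic because $\ch_2(I)=0$. There are two cosections
\[
e\mapsto(e,\ob_\kappa),\qquad e\mapsto\int_X\mathrm{tr}\big(e\circ\mathrm{At}(I)^2\big)\wedge\sigma .
\]
The second takes $\ob_\kappa$ to a non-zero multiple of $\int_\beta\kappa\lrcorner\,\sigma$ \cite{BuF}. So together they split off a non-degenerate plane containing $\ob_\kappa$, and we may take $\mathsf{E}=\mathsf{E}_{\red}\oplus\oO^{2}$. The bundle $\mathsf{E}_{\red}$ is the reduction of $\mathsf{E}$ along either isotropic line of the plane, and it contains the support of the cone. The reduced class of \cite{KiP,COT2} is given by (\ref{cone formula}) with $\mathsf{E}_{\red}$ in place of $\mathsf{E}$. We orient the plane by declaring the line $\mathbb{C}\cdot\ob_\kappa$ positive. An orientation of $\bT$ then orients $\mathsf{E}_{\red}$.

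\smallskip
The following is the usual comparison with a twistor family (cf.~\cite{BL,KoT}).

\begin{lem}\label{twistor}
Let $\xX\to\Delta$ be a deformation of $X$ over a small disc with Kodaira-Spencer class $\kappa$. In class $\beta$, the spaces of stable maps and stable pairs of $\xX/\Delta$ are those of $X$, and their virtual classes are the reduced classes. In particular, for this family,
\[
\int_{\sfp_n}\prod_i\tau(\gamma_i)=P_{n,\beta}(\gamma_1,\ldots,\gamma_l),\qquad
\int_{\sfn_g}\prod_i\tau(\gamma_i)=n_{g,\beta}(\gamma_1,\ldots,\gamma_l)
\]
when $\beta$ is primitive.
\end{lem}
\begin{proof}
Extend $\sigma$ to a relative holomorphic 2-form, whose square is a relative volume form. The function $\varphi=\int_\beta\sigma$ on $\Delta$ has a simple zero at $0$, and we may assume that it has no other zero. Let $M$ be either moduli space. Over an Artinian subspace of $M$, the class of the universal curve (resp.~$\ch_3(\mathbb{F})$) is the horizontal extension of $\beta$ and lies in $F^3H^6_{dR}$ \cite{Bl,BuF}. Its product with $\sigma\in F^2H^2_{dR}$ lies in $F^5=0$. Hence $\varphi=0$ on $M$, so $M$ lies scheme-theoretically over $0$.

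The intrinsic normal cone of $M\to\Delta$ is therefore the product of that of $M$ with $T_0\Delta$. The second factor maps to the obstruction theory by $\ob_\kappa$. For maps, this line is a complement to the kernel of the cosection. For pairs, it projects isomorphically onto the oriented real form of $\oO^2$. In both cases the Thom isomorphism removes it and leaves the reduced class. The last assertion follows since $c_3(X)=0$ rationally.
\end{proof}

\section{Regular families}

In this section, $Y\to B$ is an arbitrary CY family.

\subsection{Regular curves}

\begin{defi}
An integral compact curve $C$ in the fibre over $y\in B$ is regular if the Kodaira-Spencer map $T_yB\to H^1(C,T|_C)$ is surjective. We write $Z^{\mathrm{reg}}\subset Z(Y/B)$ for the set of regular curves.
\end{defi}

\begin{lem}\label{open}
Given classes in $H^1(Y,T)$, the integral curves $C$ for which they span $H^1(C,T|_C)$ form an open subset of $Z(Y/B)$. In particular, $Z^{\mathrm{reg}}$ is open.
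\end{lem}
\begin{proof}
By Bishop's compactness theorem, a limit of sums of two non-zero cycles is again such a sum. So integral curves form an open set. Let $\cC$ be the support of the universal cycle over this set. The sheaf $R^1\pi_*(T|_{\cC})$ is coherent, and it commutes with base change because the fibres have dimension one. Near a smooth point of $C$, the universal cycle is a family of graphs, so the fibre of $\cC$ at $C$ is generically reduced. Hence the fibre of our sheaf at $C$ is $H^1(C,T|_C)$. Now apply Nakayama's lemma.
\end{proof}

\begin{lem}\label{strata}
We have $\dim Z^{\mathrm{reg}}\leqslant b+1$. There is an open set $U\subset Z^{\mathrm{reg}}$, whose complement is analytic of dimension at most $b-2$, such that every curve in $U$ is either smooth of genus at most two or rational with one ordinary node.
\end{lem}
\begin{proof}
Let $f\colon\widetilde C\to C$ be the normalization of a regular curve, of genus $g$. Consider
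\[
0\to T|_C\to f_*f^*T\to Q\to0,
\]
where $Q$ has finite support. Since $H^1(\widetilde C,f^*T)$ is a quotient of $H^1(C,T|_C)$, the stack $\Mb_{g,0}$ is smooth of dimension $b+1-g$ at $f$.

By regularity, the image in $H^1(C,T|_C)$ of any element of $Q$ is a Kodaira-Spencer class. So every element of $Q$ is induced, modulo local vector fields on $Y$, by a first order deformation of $f$ with fixed domain. The jets of the universal map are therefore transverse to any condition invariant under fibre preserving coordinate changes of $Y$. This gives the following codimensions in $\Mb_{g,0}$:
\[
\begin{array}{ll}
\text{two points with the same image} & 4-2=2,\\
\text{a zero of } df & 4-1=3,\\
\text{two disjoint pairs of identified points} & 8-4=4,\\
\text{three points with the same image} & 8-3=5,\\
\text{two tangent smooth branches} & 7-2=5.
\end{array}
\]
Thus the normalizations of the curves excluded in the statement form constructible sets of dimension at most $b-2$. The genus is locally bounded on $Z^{\mathrm{reg}}$ and $\rho$ is proper. So the images of the closures of these sets form an analytic subset of dimension at most $b-2$. Let $U$ be its complement.
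\end{proof}

Over $U$, we have the following smooth moduli spaces, which map injectively to $U$:
\[
\begin{array}{lll}
R: & \text{rational curves}, & \dim R=b+1,\\
E: & \text{curves of arithmetic genus one}, & \dim E=b,\\
G: & \text{curves of genus two}, & \dim G=b-1,\\
N: & \text{nodal rational curves}, & \dim N=b-1.
\end{array}
\]
Here $R=\Mb_{0,0}$, while $E\subset\Mb_{1,0}$ and $G\subset\Mb_{2,0}$ are the open loci of embeddings. By regularity, all three are unobstructed over the stack of prestable curves. In particular, $N$ is a smooth divisor in $E$, and the universal curve $\eE\to E$ has smooth total space. The images of the four spaces are closed in $U$. We denote the corresponding cycles by $[R],[E],[G],[N]$.

\subsection{Stable pairs}

\begin{lem}\label{sign}
There are signs $\epsilon_g=\pm1$, depending only on $g$, such that over the smooth regular curves of genus $g$ in any CY family, $[P_{1-g}]^{\vir}$ is $\epsilon_g$ times the fundamental class.
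\end{lem}
\begin{proof}
Let $P^\circ\subset P_{1-g}$ be the open subspace of pairs $\oO\to\oO_C$ with $C$ smooth and connected, not necessarily regular. Let $\nN$ be the normal bundle of the universal curve. The complex $\dR\mathcal{H}om(\mathbb{I},\mathbb{I})_0$ has cohomology sheaves $\nN$ and $\wedge^2\nN\cong\nN^*\otimes\omega_\pi$, in degrees $1$ and $2$. The trace pairing vanishes on $\nN[-1]$, since the curve has codimension three. We obtain a triangle
\[
\dR\pi_*\nN\to\bT\to(\dR\pi_*\nN)^\vee[-2]
\]
whose first term is maximal isotropic. As in \cite{CL} and \cite[\S8]{OT1}, it determines an orientation $o'$ on $P^\circ$, with the same compatibilities as in Theorem \ref{karpov} (3).

At a regular curve, $P^\circ$ is smooth of dimension $b+1-g$, so $\mathsf{C}$ is a maximal isotropic subbundle of $\mathsf{E}$. Obstructions to deforming $C$ vanish locally along $C$, so they lie in $H^1(C,\nN)$. Hence $\mathsf{C}$ is the subbundle determined by $\dR\pi_*\nN$. For the orientation $o'$, the class (\ref{cone formula}) is therefore the fundamental class.

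The ratio of $o'$ and the canonical orientation is a sign attached to a smooth curve $C$ in a CY 4-fold, and it is locally constant in families. The deformation to the normal cone of $C$, with parameter $a$, is a CY family with volume form $a^{-3}\omega$. So the sign depends only on the triple $(C,\nN,\det\nN\cong K_C)$. For fixed $g$, these triples form a smooth connected stack.
\end{proof}

From now on, for $g=0,1,2$, we multiply the canonical orientation of $P_{1-g}$ by $\epsilon_g$.

\begin{prop}\label{pairs}
On the intersection of $U$ with an admissible set,
\[
\sfp_1=[R],\qquad\sfp_0=[E],\qquad\sfp_{-1}=[G].
\]
\end{prop}
\begin{proof}
If the cycle of a stable pair is an integral curve $C$, then $\oO_C\subset F$ has finite colength. So $\chi(F)\geqslant\chi(\oO_C)$, with equality only if $F=\oO_C$. Thus $\sfp_1$, $\sfp_0$ and $\sfp_{-1}$ are classes of top degree on $R\cup E\cup G$, $E\cup G$ and $G$ respectively. They are therefore combinations of the components of $R$, $E$ and $G$ respectively. A general point of each component is a smooth curve, and there the coefficient is $1$ by Lemma \ref{sign}.
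\end{proof}

\subsection{Stable maps to rational curves}
In this subsection and the next, we work over $U$. Let $\pi\colon\cC\to R$ be the universal $\mathbb{P}^1$-bundle. It maps to $Y$ by a fibrewise immersion, with normal bundle $\nN$ of rank three. Put $t:=c_1(T_\pi)$.

\begin{lem}\label{double}
We have $\sfd=[N]$.
\end{lem}
\begin{proof}
This is the double point formula, as in \cite{NO}. We have $\Mb_{0,1}=\cC$ and $\Mb_{0,2}=\cC\times_R\cC$. The preimage of $\Delta_{Y/B}$ is the disjoint union of the diagonal $\cC$ and a double cover of $N$. The latter is cut out transversally, by the proof of Lemma \ref{strata}. The former has excess bundle $\nN$, and $c(\nN)=c(T)/(1-\psi_1)$.
\end{proof}

Let $\Mb_g(\cC/R)$ be the space of genus $g$ stable maps of degree one to the fibres of $\pi$. The next computation is a family version of \cite{Pan}.

\begin{prop}\label{rational}
The space $\Mb_g(\cC/R)$ is open and closed in $\Mb_{g,0}$. Its contribution to $\mathsf{m}_g$ is
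\[
-\frac{\tau(c_2)}{24}\,[R]\quad\text{if }g=1,\qquad
\Big(\frac{\tau(c_2)^2}{1152}+\frac{\tau(c_3)}{2880}\Big)[R]\quad\text{if }g=2.
\]
\end{prop}
\begin{proof}
The natural map $j\colon\Mb_g(\cC/R)\to\Mb_{g,0}$ is proper and injective, and it preserves automorphism groups. Let $u\colon C'\to\mathbb{P}^1$ be a point of its source. Since $R$ is unobstructed, the cone of the map between the two deformation complexes is
\[
\mathrm{Cone}\big(\dR\Gamma(\mathbb{P}^1,\nN)\to\dR\Gamma(C',u^*\nN)\big)=H^0(\mathbb{P}^1,\nN\otimes R^1u_*\oO_{C'})[-1].
\]
These spaces form a vector bundle $\mathcal{V}$ of rank $3g$, placed in degree one. So $j$ is bijective on tangent spaces and injective on obstruction spaces. Hence it is an open and closed embedding, and the virtual class restricts to $e(\mathcal{V})\cap[\Mb_g(\cC/R)]^{\vir}$.

The ring $H^*(\cC,\mathbb{Q})$ is free over $H^*(R,\mathbb{Q})$ with basis $1,t$, and $t^2$ is pulled back from $R$. By Grothendieck-Riemann-Roch applied to $\mathcal{V}$, the push-forward of our class to $R$ is a universal polynomial in $t^2$ and the coefficients of the $c_i(\nN)$ in this basis. We may therefore compute it equivariantly, for a sum of three arbitrary line bundles on $\mathbb{P}^1$. By virtual localization \cite{GP}, it is the coefficient of $x^g$ in $\Phi|_0\cdot\Phi|_\infty$, where
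\[
\Phi=1+\sum_{h\geqslant1}\Phi_hx^h,\qquad
\Phi_h=\int_{\overline{\mathcal{M}}_{h,1}}\frac{e\big(\bE^*\otimes(T_\pi\oplus\nN)\big)}{t(t-\psi)}.
\]
Here $\overline{\mathcal{M}}_{h,1}$ is the moduli stack of stable curves and $\bE$ is the Hodge bundle.

We now impose $c_1=0$. With $\nu_i:=c_i(\nN)$, we have
\[
c_2=\nu_2-t^2,\qquad c_3=\nu_3+t\nu_2,\qquad c_4=t\nu_3.
\]
In genus one, $\int\psi=\int\lambda_1=1/24$ gives
\[
\Phi_1=\frac{c_4/t-c_3}{24t^2}=-\frac{\nu_2}{24t}.
\]
In genus two, Mumford's relations $\lambda_1^2=2\lambda_2$ and $\lambda_2^2=0$ give
\[
e\big(\bE^*\otimes(T_\pi\oplus\nN)\big)=c_4^2-\lambda_1c_3c_4+\lambda_2c_3^2-\lambda_1\lambda_2c_2c_3.
\]
The integrals of $\psi^4$, $\psi^3\lambda_1$, $\psi^2\lambda_2$, $\psi\lambda_1\lambda_2$ over $\overline{\mathcal{M}}_{2,1}$ are $\frac1{1152}$, $\frac1{480}$, $\frac7{5760}$, $\frac1{2880}$ (see \cite{FP}). Hence
\[
\Phi_2=\frac{c_4^2}{1152t^6}-\frac{c_3c_4}{480t^5}+\frac{7c_3^2}{5760t^4}-\frac{c_2c_3}{2880t^3}
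=\frac{\nu_2^2}{1152t^2}+\frac{c_3}{2880t}.
\]
It follows that
\[
t\log\Phi=-\frac{c_2+t^2}{24}\,x+\frac{c_3}{2880}\,x^2+O(x^3).
\]
Since $\pi_*\alpha=(\alpha/t)|_0+(\alpha/t)|_\infty$ and $\pi_*t^2=0$, we conclude that
\[
\Phi|_0\cdot\Phi|_\infty=\exp\Big(-\frac{\tau(c_2)}{24}\,x+\frac{\tau(c_3)}{2880}\,x^2+O(x^3)\Big).\qedhere
\]
\end{proof}

\subsection{Stable maps to curves of arithmetic genus one}
A stable map over $U$ has exactly one non-contracted component, which is birational to its image. A maximal connected contracted subcurve meets this component in one point, or in the two preimages of a node. By stability, such a subcurve has positive arithmetic genus. Therefore
\begin{equation}\label{decomp}
\Mb_{1,0}=E\sqcup\Mb_1(\cC/R),\qquad \Mb_{2,0}=G\sqcup\Mb_2(\cC/R)\sqcup M.
\end{equation}
A point of $M$ is a map $f\colon C'\to C$ with $C\in E$. It contracts a connected subcurve $A$ of arithmetic genus one to a point $p$, and it is an isomorphism over $C\setminus\{p\}$. The curve $A$ meets the rest of $C'$ in one point $q_1$ if $p$ is smooth, and in two points $q_1,q_2$ if $p$ is the node.

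So $M=M_E\cup M_N$, where $M_E=\eE\times\overline{\mathcal{M}}_{1,1}$, and $M_N$ is a bundle over $N$ with fibre $\overline{\mathcal{M}}_{1,2}$. They have dimensions $b+2$ and $b+1$. They meet where $A$ is a rational bridge carrying an elliptic tail. Near $M_E$, let $\zeta_0$ be the smoothing parameter of the node where the elliptic tail is attached. Near $M_N$, let $\zeta_1,\zeta_2$ be those of $q_1,q_2$. The following equations are of the type found in genus one by Hu-Li \cite{HL}.

\begin{lem}\label{equations}
Locally, $M$ is cut out of a manifold $W$ of dimension $b+3$, smooth over the stack of prestable curves, by the ideal
\[
(\zeta_0)\ \text{ along }M_E\setminus M_N,\qquad(\zeta_1,\zeta_2)\ \text{ along }M_N\setminus M_E,\qquad(\zeta_0\zeta_1,\zeta_0\zeta_2)\ \text{ along }M_E\cap M_N.
\]
The obstruction sheaf relative to that stack is a vector bundle $\mathrm{Ob}$ with fibres $H^1(A,\oO_A)\otimes T_p$.
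\end{lem}
\begin{proof}
Since $f_*\oO_{C'}=\oO_C$, there is an exact sequence
\[
0\to H^1(C,T|_C)\to H^1(C',f^*T)\to H^1(A,\oO_A)\otimes T_p\to0.
\]
By regularity, the first term is the image of the Kodaira-Spencer map. So the last term is the relative obstruction space. Thus $M$ is locally the zero locus of four functions on a manifold $W$ which is smooth over the stack of prestable curves and has dimension $(b-1)+4$. The $\zeta_i$ are part of a coordinate system on $W$. By dimension, $M_E=\{\zeta_0=0\}$ and $M_N=\{\zeta_1=\zeta_2=0\}$ locally.

Write $z_i$ for the stated generators, one for each $q_i$. They generate the ideal of the reduced space of $M$. It remains to show that they vanish on $M$.

Take the union of $A$ with small discs around the $q_i$, bounded by circles $\Gamma_i$. This extends to a family of bordered curves of genus one over $W$. Cap off the boundary circles, and let $\eta$ generate the Hodge line bundle of the resulting family. The function $z_i$ is the product of the parameters of the nodes which separate $\Gamma_i$ from the minimal genus one subcurve of $A$. At a node $vw=\zeta$ we have $dv=-\zeta\,dw/w^2$, and a form on $\mathbb{P}^1$ with a single double pole has no zeros. Passing these nodes one at a time, we find $\eta=z_i\eta_i$ near $\Gamma_i$. On the central fibre, $\eta_i$ extends over the disc with a pole of order exactly two at $q_i$ and no residue.

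For a holomorphic function $y$ on $Y$ near $p$, the residue theorem gives
\[
\sum_i z_i\oint_{\Gamma_i}(y\circ f)\,\eta_i=0\quad\text{in }\oO_M.
\]
At the central point, the $i$-th integral is a non-zero multiple of $d(y\circ f)(q_i)$. The branches of $C$ at $p$ are smooth with independent tangents. So we can choose one function $y$ for each branch such that the matrix of integrals is invertible. Hence $z_i=0$ on $M$.

In particular, $M$ is reduced. Its obstruction sheaf has constant fibre dimension, so it is locally free.
\end{proof}

\begin{prop}\label{elliptic}
We have
\[
\rho_*[M]^{\vir}=-\frac{\tau(c_2)}{24}\,[E]+\frac{1}{24}\,[N].
\]
\end{prop}
\begin{proof}
The class $[M]^{\vir}$ is the intersection of the zero section of $\mathrm{Ob}$ with a cone, which is locally the normal cone of $M$ in $W$. By Lemma \ref{equations}, the blow-up of $W$ along $M$ equals its blow-up along $M_N$. The preimage of $M$ in it is the reduced sum of the exceptional divisor and the preimage $\widetilde M_E$ of $M_E$. So the cone has two parts, each of multiplicity one.

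The first part is the rank two subbundle $N_{M_N/W}\otimes\oO(M_E)$ of $\mathrm{Ob}|_{M_N}$. Restrict it to a fibre $\overline{\mathcal{M}}_{1,2}$ of $M_N\to N$. Its Chern roots are $\delta-\psi_1$ and $\delta-\psi_2$, where $\delta$ is the divisor of curves with both markings on a rational tail. Both roots equal $-\lambda_1$. As $\mathrm{Ob}$ restricts to $(\bE^*)^{\oplus4}$, the quotient has Euler class $\lambda_1^2=0$. Since $\dim N$ equals the virtual dimension, this part contributes zero.

The second part is the birational image of a line subbundle of the pull-back of $\mathrm{Ob}=\bE^*\otimes T$ to
\[
\widetilde M_E=\widetilde\eE\times\overline{\mathcal{M}}_{1,1}.
\]
Here $\widetilde\eE$ is the blow-up of $\eE$ along the locus of nodes, with exceptional divisor $e$. The normal bundle of $M_E$ in $W$ is $\bE^*\otimes\omega_\pi^{-1}$, so the line subbundle is $\bE^*\otimes\omega_\pi^{-1}(e)$. Integrating the Euler class of the quotient over $\overline{\mathcal{M}}_{1,1}$ gives
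\[
-\frac1{24}\,c_2\big(T-\omega_\pi^{-1}(e)\big)=-\frac1{24}\big(c_2+(k-e)^2\big),\qquad k:=c_1(\omega_\pi).
\]
We push this forward to $E$. The fibres of $\eE\to E$ are integral of arithmetic genus one, so $\omega_\pi$ is pulled back from $E$, and $k^2$ pushes forward to zero. The class $ke$ already pushes forward to zero on $\eE$. The class $e^2$ pushes forward to minus the locus of nodes, hence to $-[N]$. Finally, $c_2$ gives $\tau(c_2)[E]$.
\end{proof}

Combining the above computations, we obtain:

\begin{thm}\label{regular thm}
On the intersection of $Z^{\mathrm{reg}}$ with an admissible set,
\[
\sfp_n=0\ \ (n\geqslant2),\qquad\sfp_1=\sfn_0=[\overline R],\qquad\sfp_0=\sfn_1=[\overline E],\qquad\sfp_{-1}=\sfn_2=[\overline G],
\]
where bars denote closures in $Z^{\mathrm{reg}}$.
\end{thm}
\begin{proof}
The first claim holds because $\dim Z^{\mathrm{reg}}\leqslant b+1$. The other classes have degree at least $2b-2$, and in these degrees restriction to $U$ is injective by Lemma \ref{strata}. On $U$, we have $\mathsf{m}_0=[R]$. By (\ref{decomp}) and Propositions \ref{rational} and \ref{elliptic},
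\begin{align*}
\mathsf{m}_1&=[E]-\frac{\tau(c_2)}{24}[R],\\
\mathsf{m}_2&=[G]-\frac{\tau(c_2)}{24}[E]+\frac1{24}[N]+\Big(\frac{\tau(c_2)^2}{1152}+\frac{\tau(c_3)}{2880}\Big)[R].
\end{align*}
Substitute these and Lemma \ref{double} into Definition \ref{classes}, and compare with Proposition \ref{pairs}.
\end{proof}

\section{Holomorphic symplectic 4-folds}

We return to $(X,\sigma)$ and a primitive class $\beta$. We may assume that $\beta$ is effective, since otherwise all moduli spaces are empty. Fix $n\geqslant-1$, and fix $\kappa$ as in Section \ref{reduced}.

\subsection{Deformation to an irreducible class}
Let $\xX\to S$ be the Kuranishi family of $X$. The base is smooth by the Bogomolov-Tian-Todorov theorem. After shrinking $S$, the fibres are K\"ahler and $\sigma$ extends to a relative symplectic form. So $\xX\to S$ is a CY family.

For $\alpha\in H_2(X,\mathbb{Z})$, the holomorphic function $\varphi_\alpha=\int_\alpha\sigma$ on $S$ vanishes wherever $\alpha$ is the class of a 1-cycle. Its differential at $0$ is $\kappa'\mapsto\pm\int_\alpha\kappa'\lrcorner\,\sigma$. We can therefore write $S$ as a polydisc $\Delta\times S'$, such that $\varphi_\beta$ is the first coordinate and $\Delta\times\{0\}$ is tangent to $\kappa$.

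Let $Z_S\subset Z(\xX/S)$ be the space of cycles of class $\beta$. It is proper over $S$ by Bishop's theorem, and it lies over $\{0\}\times S'$. So it is proper over $S'$. We write $Z_s$ for its fibre over $s\in S'$. This is the space of cycles of class $\beta$ in the family over $\Delta_s:=\Delta\times\{s\}$.

\begin{lem}\label{irreducible}
After shrinking $S$, for general $s\in S'$ every cycle in $Z_s$ is an integral curve.
\end{lem}
\begin{proof}
Non-zero proper subcycles of cycles in $Z_S$ have bounded volume. After shrinking $S$, they lie in finitely many classes $\alpha$, all effective on $X$. Their degrees lie strictly between $0$ and that of $\beta$. As $\beta$ is primitive, no such $\alpha$ is proportional to $\beta$ in $H_2(X,\mathbb{Q})$.

A curve class is determined rationally by its pairing with $H^{1,1}(X)$. So $d\varphi_\alpha$ and $d\varphi_\beta$ are independent at $0$, and $\varphi_\alpha$ is not identically zero on $\{0\}\times S'$. Take $s$ outside the zero sets of these finitely many functions.
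\end{proof}

The fibre containing these curves need not be projective. We will use the projectivity of $X$ to supply it with a divisor near each curve.

\subsection{A Stein parameter}\label{stein}
We use Siu's theorem \cite{Siu}: a locally closed Stein subspace of a complex space has a basis of Stein open neighbourhoods.

Embed the Chow variety $Z_0$ in some $\mathbb{P}^a$. Let $J$ be the smooth affine variety of idempotent $(a+1)\times(a+1)$ matrices of rank one. Let $q\colon J\to\mathbb{P}^a$ send a matrix to its image; this is Jouanolou's affine bundle. Then $Z':=q^{-1}(Z_0)$ is affine. We regard it as a closed subspace of $Z_S\times J$ by $j\mapsto(q(j),j)$.

Let $c\colon Z_0\to J$ be the continuous map sending a point to the orthogonal projection onto the corresponding line. Let $K\subset Z'$ be its graph. An element of $J$ has Hilbert-Schmidt norm at least $1$, with equality exactly for orthogonal projections. So the Stein sets $\{\|j\|<1+\varepsilon\}$ form a neighbourhood basis of $K$ in $Z'$. By Siu's theorem, $K$ has a basis of Stein neighbourhoods in $Z_S\times J$.

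\smallskip\noindent\textbf{A divisor}.
Containing a given curve imposes at least $d+1$ conditions on a hypersurface of degree $d$. So a general hypersurface section $D\subset X$ of large degree is smooth and contains no component of any cycle in $Z_0$. The variety
\[
\Sigma:=\{(x,j)\in D\times Z' : x\text{ lies on the cycle }q(j)\}
\]
is finite over $Z'$, hence affine. Let $\Omega$ be a Stein neighbourhood of $\Sigma$ in $\xX\times J$.

The coordinate vector fields of $S$ lift to holomorphic vector fields on $\Omega$ tangent to the fibres over $J$. Their flows trivialize $\Omega\to S$ near $\Omega\cap(X\times J)$, compatibly with the projection to $J$. So after replacing $\Omega$ by a smaller Stein neighbourhood of $\Sigma$, the divisor $\Omega\cap(D\times J)$ extends to a divisor $\dD\subset\Omega$, smooth over $S\times J$.

The union of the cycles parametrized by $K$ is a compact subset of $X\times J$. It meets $D\times J$ in a compact subset of $\Sigma$. Choose an open set $\Omega_1\Subset\Omega$ containing this subset, and put
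\[
Y:=(\xX\times J)\setminus(\dD\cap\partial\Omega_1),\qquad\dD_1:=\dD\cap\Omega_1.
\]
Then $Y\to S\times J$ is a CY family which contains the cycles of $K$. The divisor $\dD_1$ is closed in $Y$, and it restricts to $D$ near each of these cycles.

\smallskip\noindent\textbf{An admissible set}.
The GIT construction of $P_n(X,\beta)$ \cite{LP,PT} provides an ample line bundle which is a product of powers of determinants $\det\dR\pi_*\mathbb{F}(mD)$. Replacing $D$ by $\dD_1$, we get a line bundle $L$ on $P_n(Y/S\times J)$. It is ample on the fibres of $\rho$ over $K$, hence $\rho$-ample over a neighbourhood of $K$. So we can fix Stein open sets
\[
K\subset Z^0\Subset Z^1\Subset Z(Y/S\times J)\cap(Z_S\times J)
\]
such that $L$ is $\rho$-ample over $Z^1$ and every cycle of $Z^1$ has degree $D\cdot\beta>0$ on $\dD_1$. In particular, $Z^0$ is admissible.

Since $J$ is a manifold, $c$ extends continuously to a neighbourhood of $Z_0$ in $Z_S$. By properness, there is a smaller polydisc $S''\subset S'$ such that $c$ is defined on $Z_s$ for all $s\in S''$, and its graph $K_s$ over $Z_s$ lies in $Z^0$.

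\subsection{Regluing}

\begin{prop}\label{perturb}
Let $s\in S''$ be such that $Z_s$ consists of integral curves. There are a ball $H\subset\mathbb{C}^m$ around $0$ and a CY family $\widehat Y\to B:=S\times J\times H$ with the following properties.
\begin{enumerate}
\item Its restriction to $0\in H$ is an open subfamily of $Y$ containing all cycles of $Z^1$.
\item The set $Z^0\times\{0\}$ has an admissible neighbourhood in $Z(\widehat Y/B)$.
\item Every point of $K_s\times\{0\}$ is a regular curve of $\widehat Y/B$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\alpha$ be a relative 2-form on $\Omega$ with poles along $\dD$. The equation $\xi\lrcorner\,\omega=d\alpha$ defines a vertical vector field $\xi$ on $\Omega\setminus\dD$, whose flow preserves $\omega$. It is a \v{C}ech cocycle for the cover $Y=\Omega_1\cup(Y\setminus\dD_1)$, so it has a class $[\xi]\in H^1(Y,T)$.

We claim that these classes span $H^1(C,T|_C)$ for each $C\in K_s$. The divisor $\dD_1$ is ample on $C$. So $H^1(C,T|_C)$ is spanned by the classes of principal parts along the finite set $C\cap\dD_1$, and it suffices to realize every such principal part.

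Work in the fibre $F$ of $\Omega\to S\times J$ over the point below $C$, and identify $T$ with $\wedge^3T^*$ by $\omega$. Let $I_C$ be the ideal of $C\cap F$. For each $k$, the rule $\alpha\mapsto d\alpha|_C$ defines a map
\[
\mu_k\colon I_C\cdot\wedge^2T^*(k\dD)\to\wedge^3T^*(k\dD)|_C,\qquad y\,\alpha'\mapsto dy\wedge\alpha'\quad(y\in I_C),
\]
which is $\oO_F$-linear. It is surjective at smooth points of $C$, because the conormal space has codimension one in $T^*$. At a point of $C\cap\dD_1$, its cokernel has finite length, so it is killed by a power of the local equation of $\dD$. Any meromorphic germ at this point therefore lies in the image of $\mu_k$ for $k\gg0$.

Since $F$ is Stein, Cartan's Theorem B gives a global section of the source of $\mu_k$ with any prescribed finite jets along $C\cap\dD_1$. By the same theorem, it extends to a section of $\wedge^2T^*(k\dD)$ on $\Omega$. This proves the claim. By Lemma \ref{open} and the compactness of $K_s$, there are finitely many such fields $\xi_1,\ldots,\xi_m$ whose classes span $H^1(C,T|_C)$ for all $C\in K_s$.

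The cycles of $Z^1$ lie in a compact subset of $Y$. Cover it by open sets $Y_1\Subset\Omega_1$ and $Y_2\Subset Y\setminus\dD_1$. For $h$ in a small ball $H$, the time one flow of $\sum h_i\xi_i$ is defined, and uniformly close to the identity, on a fixed neighbourhood of $\overline Y_1\cap\overline Y_2$. Glue $Y_1\times H$ to $Y_2\times H$ by this flow. For small $H$, the graph of the gluing map is closed, so the result $\widehat Y$ is Hausdorff (cf.~\cite[\S2.2]{KaT}). The flow is vertical and preserves $\omega$. Hence $\widehat Y\to B$ is a CY family satisfying (1). At $h=0$, the Kodaira-Spencer class of $\partial/\partial h_i$ is $\pm[\xi_i]$, which gives (3).

The divisor $(\dD_1\cap Y_1)\times H$ avoids the gluing region, so it is closed in $\widehat Y$. Thus $L$ extends to $P_n(\widehat Y/B)$, and it is $\rho$-ample over a neighbourhood of the Stein subspace $Z^1\times\{0\}$. By Siu's theorem, this neighbourhood can be taken Stein, which gives (2).
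\end{proof}

\subsection{The conjecture for primitive classes}

\begin{thm}\label{main}
Let $X$ be a projective holomorphic symplectic 4-fold and $\beta$ a primitive curve class. Give $P_n(X,\beta)$ the canonical orientation, multiplied by $\epsilon_{1-n}$ when $|n|\leqslant1$. Then $P_{n,\beta}(\gamma_1,\ldots,\gamma_l)=0$ for $n\geqslant2$, and
\[
P_{1,\beta}(\gamma_1,\ldots,\gamma_l)=n_{0,\beta}(\gamma_1,\ldots,\gamma_l),\qquad P_{0,\beta}(\gamma)=n_{1,\beta}(\gamma),\qquad P_{-1,\beta}=n_{2,\beta}.
\]
All these numbers are integers.
\end{thm}
\begin{proof}
Restrict everything to $S''\subset S'$. Let $\theta$ be the pull-back of the Thom class of the diagonal of $J$ under
\[
Z^0\to J\times J,\qquad(z,j)\mapsto(c(z),j).
\]
It is an integral class supported on the graph of $c$, and it has degree one along $J$. Extend the $\gamma_i$ by $H^*(\xX,\mathbb{Z})=H^*(X,\mathbb{Z})$. We may assume that $\prod_i\tau(\gamma_i)$ has degree $2n+2$.

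Let $\mathsf{a}$ be the class $\sfp_n$ of the family $Y\to S\times J$ on $Z^0$, or the class $\sfn_{1-n}$ if $n\leqslant1$. For $s\in S''$, let $i_s^!$ be the Gysin restriction to $\Delta_s\times J$, and put
\[
I_s(\mathsf{a}):=\int_{i_s^!\mathsf{a}}\theta\cup\prod_i\tau(\gamma_i).
\]
The graph of $c$ is proper over $S''$. So $\big(\theta\cup\prod_i\tau(\gamma_i)\big)\cap\mathsf{a}$ pushes forward to a multiple of $[S'']$, and this multiple is $I_s(\mathsf{a})$. Hence $I_s(\mathsf{a})$ does not depend on $s$.

First take $s=0$. By base change (Lemma \ref{base change}), $i_0^!\mathsf{a}$ is the restriction to an open set of the product of $[J]$ with the corresponding class of the family over $\Delta_0$. By Lemma \ref{twistor},
\[
I_0(\sfp_n)=P_{n,\beta}(\gamma_1,\ldots,\gamma_l),\qquad I_0(\sfn_{1-n})=n_{1-n,\beta}(\gamma_1,\ldots,\gamma_l).
\]

Next take a general $s$ as in Lemma \ref{irreducible}, and apply Proposition \ref{perturb}. The number $I_s(\mathsf{a})$ depends only on the restriction of $i_s^!\mathsf{a}$ to a neighbourhood of $K_s$. On a small such neighbourhood, $i_s^!\mathsf{a}$ is the Gysin restriction to $\Delta_s\times J\times\{0\}$ of the corresponding class on the regular locus of $\widehat Y/B$. Theorem \ref{regular thm} now gives $I_s(\sfp_n)=0$ for $n\geqslant2$, and $I_s(\sfp_n)=I_s(\sfn_{1-n})$ for $|n|\leqslant1$.

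In the latter case, the common value is the pairing of an integral cohomology class with the Gysin restriction of one of the integral cycles $[\overline R]$, $[\overline E]$, $[\overline G]$. So it is an integer.
\end{proof}

\end{document}
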